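\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{lemA}{Lemma A}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rf}{rf}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

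\title{Irreducibility and ramification of the regularized quantum differential equation of a Fano fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the regularized quantum differential equation of every Fano fourfold is irreducible and symplectic, and that its ramification defect is at most $b_4-b_2$. This settles Golyshev's low ramification problem in dimension four. The same argument shows that the equation of every Fano fivefold of index at least two is extremal.
\end{abstract}

\section{Introduction}

The idea of classifying Fano manifolds through their regularized quantum differential equations goes back to Golyshev \cite{Go}; see also \cite{GS}. Coates, Corti, Galkin, Golyshev and Kasprzyk \cite{CCGGK} developed it into a program for Fano fourfolds. The program rests on Golyshev's observation that these equations have very little ramification. A non-trivial irreducible local system $\V$ on a punctured projective line satisfies $\rf\V\geq 2\rk\V$, where $\rf\V$ is the sum of the codimensions of the invariants of the local monodromies. The difference $\rf\V-2\rk\V$ is the ramification defect, and $\V$ is called extremal when the defect vanishes. The equation of a Fano manifold is expected to be extremal or of low ramification (\cite[\S5]{CCGGK}, \cite[\S2, \S9]{CGKS}). For threefolds, extremality is known from the classification and the computation of all quantum periods (\cite{CCGGK}, \cite{CCGK}). For the 35 families of fourfolds of index greater than one, the numerical computations of \cite{CGKS} give defect $0$ or $1$. These verifications require an explicit model of the manifold, and fourfolds of index one have not been classified.

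In this paper we treat all Fano fourfolds, using neither a classification nor a mirror. We show that the equation is irreducible and that its defect is at most the number of independent primitive Hodge classes of middle degree. This is the meaning we give to ``low ramification''. To our knowledge the expectation of such a bound is also due to Golyshev, and our contribution is its proof. The bound is attained by a fourfold of defect $2$. The theorem also covers the fivefolds without rational curves of anticanonical degree one, where it gives extremality. In higher dimensions it needs two hypotheses, and the problem for arbitrary Fano manifolds remains open.

The main point is that the Poincar\'e pairing is flat for the quantum connection, so that the orthogonal complement of a subconnection is a subconnection. We apply this to the subconnection generated by the flat section attached to a point. Unless this subconnection is isotropic, the Hodge--Riemann relations at the large radius limit show that it is irreducible, up to a radical which does not affect the regularized equation. We exclude the isotropic case by counting rational curves through two general points.

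Two deep results are used as black boxes: Mochizuki's theorem on pull-backs of semisimple connections \cite{Mo}, and Chen's solution of the exponential type conjecture \cite{Ch}. The closest precedents for our count of curves are the following. Tian \cite{Ti} found non-zero invariants with two point insertions on Fano fourfolds of pseudo-index at least two. Wu \cite{Wu} uses the positivity of one-point descendants and gives a positivity criterion for descendants with two point insertions. We need more than positivity, namely a lower bound of the correct order of growth. The interpretation of point descendants as volumes of spaces of based maps comes from Givental \cite{Gi1} and Braverman \cite{Br}.

The paper is arranged as follows. \S2 contains the main theorem (Theorem \ref{thm:main}) and reduces it to an estimate for point descendants, which is proved in \S3. In \S4 we determine the order and the defect for a product of two Hirzebruch surfaces without computing the operator. The appendix treats the Laplace transform.

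\section{The main theorem and its proof}

Let $X$ be a complex Fano manifold of dimension $n\geq2$. We put $c_1=c_1(X)$ and $h=\lfloor n/2\rfloor$. The degree of a curve always means its anticanonical degree. For a curve class $\beta$ of degree $d\geq 2$, let $p_\beta=\langle\psi^{d-2}\pt\rangle_{0,1,\beta}$ be the genus zero descendant invariant of a point. We put $p_\beta=0$ if $d=1$. The quantum period and the regularized quantum period are
\[
G(t)=1+\sum_{\beta\neq0}p_\beta t^{c_1\cdot\beta}=\sum_{d\geq0}p_dt^d,
\qquad
\widehat G(t)=\sum_{d\geq0}d!\,p_dt^d .
\]
Following \cite{CCGGK}, we denote by $Q_X$ and $\widehat Q_X$ the differential operators of lowest order with polynomial coefficients which annihilate $G$ and $\widehat G$. Let $\V_X$ be the local system of solutions of $\widehat Q_X$.

Let $H_k$ be the complex span of the rational Hodge classes in $H^{2k}(X,\Q)$, and put $H=\bigoplus_kH_k$. We write $a_k$ for the component of $a\in H$ in $H_k$, $(a,b)$ for the Poincar\'e pairing, and $N$ for the cup product with $c_1$. The pairing is non-degenerate on $H$, and $N$ satisfies the hard Lefschetz theorem on $H$. We use the Hodge--Riemann relations in the following form:
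\begin{equation}\label{HR}
a\in H_h\ \text{real},\quad N^{n-2h+1}a=0,\quad (a,N^{n-2h}a)=0
\quad\Longrightarrow\quad a=0.
\end{equation}
We put $\pr(X)=\dim H_h-\dim H_{h-1}$ if $n$ is even, and $\pr(X)=0$ if $n$ is odd. This is the number of Jordan blocks of $N$ of size one. Let $A=\bigoplus_kA_k$ be the subring of $H$ generated by $H_1=H^2(X,\C)$. We consider two conditions.
\begin{itemize}
\item[(H)] $H_k=A_k$ for all $k<h$.
\item[(P)] Every rational curve on $X$ has degree at least $n-3$.
\end{itemize}
Condition (H) always holds when $n\leq5$, and (P) always holds when $n\leq4$. By the hard Lefschetz theorem, (H) implies $H_k=A_k$ for $k>n-h$ as well.

\begin{thm}\label{thm:main}
Suppose that $X$ satisfies {\rm(H)} and {\rm(P)}. Then $\widehat Q_X$ is Fuchsian, and $\V_X$ is non-trivial, irreducible and self-dual. The monodromy at $t=0$ is unipotent, with exactly one Jordan block of size $n$ and no larger block. Moreover,
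\[
0\leq\rf\V_X-2\rk\V_X\leq\pr(X).
\]
In particular, $\V_X$ is extremal if $n$ is odd.
\end{thm}

\begin{cor}\label{cor:main}
{\rm(1)} Under the assumptions of Theorem \ref{thm:main}, the flat bilinear form on $\V_X$ is unique up to a scalar and is $(-1)^{n-1}$-symmetric. It is a bilinear expression in two solutions and their derivatives with coefficients in $\C(t)$.

{\rm(2)} For every Fano fourfold, $\widehat Q_X$ is irreducible and has symplectic monodromy. Its order is an even number between $4$ and $2b_2+2$, and its ramification defect is at most $b_4-b_2$.

{\rm(3)} For every Fano fivefold of index at least two, $\V_X$ is extremal.
\end{cor}

We begin with the quantum connection; see \cite[Chapter 10]{CK}. Let $\T$ be the torus with character lattice $H_2(X,\Z)/\text{torsion}$. We write $q^\beta=e^{\delta\cdot\beta}$ with $\delta\in H_1$, and $\partial_Dq^\beta=(D\cdot\beta)q^\beta$ for $D\in H_1$. The small quantum multiplication $D*_q$ is a finite sum of algebraic correspondences with monomial coefficients. It therefore preserves $H$, and $\nabla_D=\partial_D-D*_q$ defines an algebraic integrable connection $\cH$ on the trivial bundle over $\T$ with fiber $H$. Its flat sections are
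\begin{equation}\label{flat}
s^a(\delta)=L(q)(e^\delta\cup a),\qquad
L(q)a=a+\sum_{\beta\neq0}q^\beta\ev_{2*}\Bigl(\frac{\ev_1^*a}{1-\psi_1}\cap[\overline M_{0,2}(X,\beta)]^{\vir}\Bigr),
\end{equation}
where $a\in H$. The series converges for all $q$, because along each curve $t\mapsto t^{c_1}q$ the system has only a simple pole at $t=0$ in the finite plane. We put $s=s^{\pt}$. The string equation gives $(1,s)=1+\sum p_\beta q^\beta$.

To an algebraic subconnection $\cV\subset\cH$ we attach the space $V$ of those $a$ for which $s^a$ is a section of $\cV$. The monodromy acts by $e^{2\pi iD}$ with $D\in H^2(X,\Z)$, so $V$ is an $A$-submodule of $H$. We always use a calligraphic letter for a connection and the roman letter for its space.

Let $\varepsilon$ act on $H_k$ by $(-1)^k$, and let $\iota$ be the involution $q^\beta\mapsto(-1)^{c_1\cdot\beta}q^\beta$ of $\T$. The coefficient of $q^\beta$ in $D*_q$ maps $H_k$ to $H_{k+1-c_1\cdot\beta}$, so $\varepsilon\circ(D*_q)=-(D*_{\iota q})\circ\varepsilon$. Since $D*_q$ is self-adjoint, $(\varepsilon s^a(\delta+\pi ic_1),s^b(\delta))$ is constant. Letting $q\to0$, we find that its value is $[e^{\pi iN}a,b]$, where
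\[
[a,b]=(\varepsilon a,b).
\]
Thus we have a flat perfect pairing between $\iota^*\cH$ and $\cH$. Every subconnection $\cV$ has an orthogonal subconnection $\cV^\perp$, whose space is the orthogonal complement $V^\perp$ for $[\ ,\ ]$. Note that $[b,a]=(-1)^n[a,b]$ and $[Na,b]=-[a,Nb]$.

Let $\cW$ be the smallest subconnection of which $s$ is a section, and put $\cR=\cW\cap\cW^\perp$. The connection and $s$ have real coefficients, so $W$ and $R$ are stable under complex conjugation. We call $\cW$ isotropic if $\cR=\cW$.

\begin{prop}\label{prop:structure}
Suppose that {\rm(H)} holds and that $\cW$ is not isotropic. Then $\cW/\cR$ is irreducible, $N^nW=\C\,\pt$, $\pt\notin R$ and $NW\cap R=0$. If $n$ is even, $R=0$. If $n$ is odd, $N$ has no Jordan block of size one on $W/R$.
\end{prop}

\begin{proof}
If $\pt\in W^\perp$, the minimality of $\cW$ gives $\cW\subset\cW^\perp$. Hence $\pt\notin W^\perp$. This means that some $a\in W$ has $a_0\neq0$, and so $N^nW=\C\,\pt$. Let $\cV$ be a proper subconnection of $\cW$. Then $\pt\notin V$, so $N^nV=0$, that is, $\pt\in V^\perp$. Therefore $W\subset V^\perp$ and $V\subset R$. This proves the irreducibility.

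Let $r\in R$ be non-zero, with lowest non-zero component $r_k$. For $b\in A_{n-k}$ we have $b\cup r=(b,r_k)\pt\in R$, so $r_k$ is orthogonal to $A_{n-k}$. By (H) this forces $h\leq k\leq n-h$. In other words,
\begin{equation}\label{range}
R\subset H_{\geq h},\qquad R\cap H_{>n-h}=0.
\end{equation}
Let $r\in R$ be real. By (\ref{range}) we have $N^{n-2h+1}r=0$. We also have $0=[r,N^{n-2h}r]=\pm(r_h,N^{n-2h}r_h)$. Thus $r_h=0$ by (\ref{HR}), and $R\subset H_{>h}$. If $n$ is even, (\ref{range}) now gives $R=0$.

Let $n=2h+1$. Then (\ref{range}) gives $NR=0$. Put $U=\{a\in W\mid Na\in R\}$ and let $a\in U$ be real. Since $Na\in H_{>h}$, the hard Lefschetz theorem gives $a\in H_{\geq h}$. Moreover $N^2a=0$ and $0=[a,Na]=\pm(a_h,Na_h)$. By (\ref{HR}) we obtain $U\subset H_{>h}$. It follows from (\ref{range}) that $NU=0$, which means $NW\cap R=0$. It also follows that $[U,U]=0$. On the non-degenerate space $W/R$ we therefore have $\ker N\subset(\ker N)^\perp=\operatorname{im}N$, and there is no block of size one.
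\end{proof}

Next we restrict to the anticanonical direction. Let $\kappa:\Gm\to\T$ be given by $q^\beta=t^{c_1\cdot\beta}$, and write $s(t)$ for $s(\kappa(t))$. Subconnections of $\kappa^*\cH$ again have spaces in $H$, with monodromy $e^{2\pi iN}$. Let $\deg$ act on $H_k$ by $k$, and let $K$ be the quantum multiplication by $c_1$ at $q=1$. For a flat section $\sigma$, the function $\tilde\sigma=t^{\deg-n}\sigma$ satisfies
\begin{equation}\label{ode}
\frac{d\tilde\sigma}{dt}=\Bigl(K+\frac{\deg-n}{t}\Bigr)\tilde\sigma .
\end{equation}
In particular, flat sections grow at most exponentially in $|t|$. For a subconnection $\cV\subset\kappa^*\cH$, the map $t\mapsto t^{\deg}\cV_t$ is a morphism from $\Gm$ to a Grassmannian, so it has a value $V_\infty$ at $t=\infty$. Applying the connection (\ref{ode}) to local sections at $\infty$, we see that $KV_\infty\subset V_\infty$.

\begin{prop}\label{prop:nonisotropic}
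If {\rm(H)} and {\rm(P)} hold, $\cW$ is not isotropic.
\end{prop}

\begin{proof}
We use Theorem \ref{thm:estimate} below. Suppose that $\cW$ is isotropic. Since $\iota\kappa(t)=\kappa(-t)$, the spaces $(-t)^{\deg}\cW_{\kappa(-t)}$ and $t^{\deg}\cW_{\kappa(t)}$ are orthogonal for the Poincar\'e pairing. Hence $(W_\infty,W_\infty)=0$. Choose a norm on $H$ and a sequence $t\to+\infty$ along which $\tilde s/\|\tilde s\|$ converges. The limit is a non-zero real vector $v\in W_\infty$. We shall show that $v$ is orthogonal to $H$, which is a contradiction.

We have $(1,\tilde s)=G$ and $(\tilde s,\tilde s)=t^{-n}(s,s)$. Theorem \ref{thm:estimate} (3) gives $0=(v,v)\geq c(1,v)^2$. Therefore $G/\|\tilde s\|\to0$ along our sequence. We claim that for $j\geq1$,
\begin{equation}\label{step}
(H_{<j},v)=0\quad\Longrightarrow\quad(A_j,v)=0.
\end{equation}
For $D_1,\dots,D_j\in H_1$ we have $\partial_{D_1}\cdots\partial_{D_j}(1,s)=(\gamma,s)$, where
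\[
\gamma=(\partial_{D_1}+D_1*_q)\cdots(\partial_{D_j}+D_j*_q)1
=D_1\cdots D_j+\sum_{\beta\neq0}q^\beta\gamma^\beta,
\qquad\gamma^\beta\in H_{\leq j-c_1\cdot\beta}.
\]
Restricting to $\kappa$ and dividing by $t^j$, we obtain
\[
t^{-j}\sum_\beta\prod_{l=1}^j(D_l\cdot\beta)\,p_\beta t^{c_1\cdot\beta}
=(D_1\cdots D_j,\tilde s)+\sum_{\beta\neq0}\ \sum_{i\leq j-c_1\cdot\beta}t^{c_1\cdot\beta+i-j}(\gamma^\beta_i,\tilde s).
\]
On effective classes $|D_l\cdot\beta|$ is bounded by a multiple of $c_1\cdot\beta$. Hence the left-hand side is $O(G)$ by Theorem \ref{thm:estimate} (1) and (2). The last sum is finite, and in each of its terms $i<j$ and the exponent of $t$ is non-positive. Dividing by $\|\tilde s\|$ and passing to the limit proves (\ref{step}).

By (H) and (\ref{step}), $v$ is orthogonal to $H_{<h}$ and to $A_h$. If $n$ is odd, $v$ is even orthogonal to $H_h$. For $n=3$ this holds because $H_1=A_1$. For $n\geq5$, Theorem \ref{thm:estimate} (1) shows that $v_{h+1}$ is a limit of classes of effective real cycles. Since $(c_1^h,v_{h+1})=0$, their volumes tend to zero, and $v_{h+1}=0$.

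In all cases we now have $v\in H_{\leq h}$. By (\ref{step}), $v$ is orthogonal to $A_{n-h}$, which contains $N^{n-2h+1}H_{h-1}$. Thus $N^{n-2h+1}v_h=0$. Since $K-N$ does not raise the degree and $KW_\infty\subset W_\infty$, we also have
\[
(v_h,N^{n-2h}v_h)=(v,K^{n-2h}v)=0.
\]
Hence $v_h=0$ by (\ref{HR}), and $v$ is orthogonal to $H_{\leq n-h}$. For $j>n-h$ we have $H_j=A_j$, so (\ref{step}) finishes the proof.
\end{proof}

We now state the two results quoted in the introduction.
\begin{itemize}
\item \cite[Theorem 16.2.7]{Mo}. The pull-back of a semisimple algebraic integrable connection by a morphism of smooth quasi-projective complex varieties is semisimple. No regularity is assumed.
\item \cite[Theorem 1.3]{Ch}. The system (\ref{ode}) has unramified exponential type at $t=\infty$. That is, over $\C((1/t))$ it is a direct sum of regular connections twisted by exponentials $e^{ct}$ with $c\in\C$.
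\end{itemize}
The second result is stated in \cite{Ch} for the whole cohomology of a closed monotone symplectic manifold, in the variable $-1/t$ and up to a twist by $t^{n/2}$. It applies to $X$ by \cite{Si}, and the property passes to subquotients.

\medskip\noindent
(Proof of Theorem \ref{thm:main}) By Propositions \ref{prop:structure} and \ref{prop:nonisotropic}, $\cW/\cR$ is irreducible. By Mochizuki's theorem, $\kappa^*(\cW/\cR)$ is a direct sum of irreducible connections. Since $N^n$ has rank one on $W/R$, it is non-zero on exactly one summand $\cM$. The pairing identifies the dual of $\kappa^*(\cW/\cR)$ with its pull-back by $t\mapsto-t$. By uniqueness, the same is true of $\cM$.

The operator $N$ has at most $\pr(X)$ blocks of size one on $M$. If $n$ is odd, this follows from Proposition \ref{prop:structure}. If $n$ is even, we have $H=W\oplus W^\perp$, so $M$ is a direct summand of $H$ as a $\C[N]$-module, and its Jordan blocks are among those of $H$.

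Let $\cM'\subset\kappa^*\cW$ be the inverse image of $\cM$. Since $NW\cap R=0$, the ranks of $N$ on $M'$ and on $M$ are equal. We use the notation of Lemma A in the appendix. The intersection $\cM^\vee\cap\cN(\cM')$ has $t$-torsion quotient in $\cM^\vee$, so $\cN(\cM)\subset\cN(\cM')$. By Lemma A (2), the Fourier transforms of these two modules have the same generic rank. They therefore define the same differential module over $\C(\lambda)$, which is irreducible by Lemma A (3).

By Lemma A (1), the linear form $\varphi=(1,\cdot)$ belongs to $\cN(\cM')$. Since $\pt\in NM'$, there is $a\in M'$ with $(e^{2\pi iN}-1)a=\pt$. The function $(1,s^a)$ is integrable at $t=0$, so
\[
I_a(\varphi)=\int_0^\infty e^{-\lambda t}G(t)\,dt=\lambda^{-1}\widehat G(1/\lambda).
\]
Thus the differential module generated by $\widehat G(1/\lambda)$ is a non-zero quotient of the irreducible module above, and is isomorphic to it. Under $t=1/\lambda$, the local system $\V_X$ is then the one which Lemma A attaches to $\cM$. All the assertions follow from that lemma. \qed

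\medskip\noindent
(Proof of Corollary \ref{cor:main}) Schur's lemma gives the uniqueness of the form, and regularity gives the rationality of its coefficients. This is the argument used for intersection matrices in \cite[\S2]{MT}. By uniqueness the form is symmetric or alternating. For a unipotent orthogonal (resp.\ symplectic) matrix, the blocks of a given even (resp.\ odd) size come in pairs. The single block of size $n$ therefore determines the sign. For $n=4$, the blocks of $N$ on $M$ are one of size $5$, at most $b_2-1$ of size $3$, and some of size $1$. The order of $\widehat Q_X$ is the rank of $N$ on $M$, which gives (2). A fivefold of index at least two satisfies (P), which gives (3). \qed

\medskip
Condition (P) was used only in Proposition \ref{prop:nonisotropic}. Every solution of $Q_X$ has the form $(1,s^a)$ with $a\in W$. If one of them involves $(\log t)^n$, then $N^nW\neq0$ and $\cW$ is not isotropic. Hence Theorem \ref{thm:main} also holds when (P) is replaced by the existence of such a solution.

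\section{Point descendants and based rational curves}

In this section we assume (P), but not (H).

\begin{thm}\label{thm:estimate}
{\rm(1)} We have $p_\beta\geq0$ for all $\beta$. If $n\geq5$ is odd, each coefficient of the series $s_{h+1}(t)$ is the class of an effective cycle with rational coefficients.

{\rm(2)} For each $j\geq0$, $\sum_dd^jp_dt^d=O(t^jG(t))$ as $t\to+\infty$.

{\rm(3)} There is $c>0$ such that $(s(t),s(t))\geq c\,t^nG(t)^2$ for all large $t>0$.
\end{thm}

We recall some facts from \cite[II.3, IV.3, V.2]{Ko}. A morphism $f:\PP^1\to X$ is free if $f^*T_X$ is globally generated, and very free if $f^*T_X$ is ample. We count constant maps as free. Very free morphisms exist in some degree $d_0>n$, and the pairs $(f(\infty),f(0))$ for such $f$ form a dense open set $O\subset X\times X$. We fix a very general point $(x,y)\in O$. Every morphism through $x$ or $y$ is free. Hence the scheme $Z_d(x)$ of morphisms of degree $d$ with $f(\infty)=x$ is smooth of pure dimension $d$, or empty.

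Evaluation at $0$ is smooth on the variety of all free morphisms. Passing to very general fibers of the evaluation at $\infty$, we obtain the following rule. If a closed set $\Gamma\subset X\times X$ belongs to a countable list fixed before $(x,y)$, then the condition $(f(0),g(0))\in\Gamma$ has codimension at least $2n-\dim\Gamma$ in $Z_d(x)\times Z_{d'}(y)$. The analogous rule holds for a condition on $f(0)$ alone. The condition $f(0)=y$ has codimension $n$ in $Z_d(x)$.

For $d\geq1$, let $\overline M_d(x)$ be the stack of stable maps $(C,z_1,z_2,f)$ of genus zero and degree $d$ with $f(z_1)=x$. Let $\overline M_d(x,y)$ be the substack where also $f(z_2)=y$. Their virtual dimensions are $d-1$ and $k=d-n-1$. Let $C_1$ be the component containing $z_1$. We identify it with $\PP^1$, up to scaling of the coordinate $w$, so that $z_1=\infty$ and $0$ is either $z_2$ or the node leading to $z_2$. The \emph{head} at $z_1$ is the union of $C_1$ and the trees attached to $C_1$ at points other than $0$. By stability, the head and each of these trees have positive degree.

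Embed $X$ in $\PP^r$ by $-mK_X$, with $x=[1:0:\dots:0]$. Write $f|_{C_1}$ by coprime polynomials in $w$. For every subcurve of degree $e$ attached to $C_1$ at a point $w_0$, including $w_0=0$, multiply all of them by $(w-w_0)^{me}$. This gives polynomials $F_0,\dots,F_r$, where we take $F_0$ monic of degree $md$, and the others have smaller degree. The construction is algebraic in families (\cite{Gi1}, \cite[Lemma 2.6]{LLY}). For $1\leq j\leq md$, the coefficient $c_{ij}$ of $w^{md-j}$ in $F_i$ is a section of the $j$-th power of the cotangent line at $z_1$. The $c_{ij}$ have no common zero, because the head has positive degree. They define a morphism
\[
\pi_1:\overline M_d(x)\longrightarrow P_d
\]
to a weighted projective stack, and $\psi_1$ is the pull-back of the ample class $c_1(\mathcal O(1))$, which we also denote by $\psi_1$. The image point depends only on $f|_{C_1}$ and on the positions and degrees of the trees of the head. We regard $P_e$, for $e\leq d$, as the substack of $P_d$ where $c_{ij}=0$ for $j>me$. The image point lies in $P_e$ exactly when the head has degree at most $e$. The same construction at $z_2$ gives $\pi=(\pi_1,\pi_2)$ on $\overline M_d(x,y)$.

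\begin{lem}\label{lem:head}
The heads of degree $e$ with $\tau$ trees have an image of dimension at most $e-1-\tau$ under $\pi_1$.
\end{lem}

\begin{proof}
If $f|_{C_1}$ has degree $e_0$, it depends on $e_0$ parameters. Rational curves of degree one are not free, so they sweep out a closed set which does not contain $x$. Once $f|_{C_1}$ is given, a tree of degree one therefore has only finitely many possible positions. Any other tree has one parameter for its position. Thus a tree of degree $e'$ contributes at most $e'-1$ parameters. Scaling $w$ removes one parameter.
\end{proof}

A condition on $f|_{C_1}(0)$ lowers this count by its codimension in $Z_{e_0}(x)$. We let $B_d(x)\subset P_d$ be the closure of $[Z_d(x)/\Gm]$.

\medskip\noindent
(Proof of Theorem \ref{thm:estimate} (1) and (2)) Let $j=0$, or let $j=h$ with $n\geq5$ odd. The coefficient of $t^d$ in $s_{n-j}$ is $\ev_{2*}(\psi_1^{d-1-j}\cap[\overline M_d(x)]^{\vir})$. The locus of irreducible curves is unobstructed, so the virtual class is the class of its closure plus a cycle supported on reducible curves. A component of the latter cycle contributes nothing if its image under $\pi_1$ has dimension less than $d-1-j$. It also contributes nothing if its image under $(\pi_1,\ev_2)$ has dimension less than $d-1$.

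If $z_2\in C_1$ at the generic point of the component, then $\ev_2$ is determined by $\pi_1$, and Lemma \ref{lem:head} puts us in the second case. Otherwise the subcurve attached at $0$ has some degree $e\geq1$, and the image under $\pi_1$ has dimension at most $d-1-e$. By (P) we have $e>j$ unless $n=5$ and $e=j=2$. In this last case, if the node maps to a non-free curve of degree two, the image under $\pi_1$ has dimension at most $d-4$. If it does not, the subcurve maps to one of finitely many curves through the image of the node. The image under $(\pi_1,\ev_2)$ then has dimension at most $d-2$.

So only the closure of the irreducible locus contributes. The argument applies to each class $\beta$ separately, and $\psi_1$ is semiample. This proves (1), and also
\begin{equation}\label{volume}
p_d=\int_{B_d(x)}\psi_1^{d-1}.
\end{equation}
In particular $p_{d_0}>0$, and $G(t)\to\infty$. Since $G$ is entire of exponential growth, Cauchy's estimate gives $p_d\leq(C/d)^d$ for some $C$. Putting $C'=2C$, we see that
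\begin{equation}\label{tail}
\sum_{d>C't}d^jp_dt^d\leq\sum_{d\geq1}d^j2^{-d}.
\end{equation}
The remaining terms sum to at most $(C't)^jG(t)$, which proves (2). \qed

\medskip
For (3) we must control the chains which join the two heads. Let $\Gamma_e\subset X\times X$ be the closed set of pairs joined by a chain of rational curves of total degree at most $e$. It contains the diagonal $\Gamma_0$.

\begin{lem}\label{lem:chain}
We have $\dim\Gamma_e\leq n+e+1$, and equality is possible only if $e=n-3\geq1$.
\end{lem}

\begin{proof}
We use induction on $e$. Let $\Gamma$ be a component of $\Gamma_e$ other than the diagonal. Then $e\geq1$, and $e\geq n-3$ by (P). If $\Gamma$ dominates neither factor, $\dim\Gamma\leq2n-2$, and the assertion follows. Suppose that $\Gamma$ dominates, say, the first factor. For very general $(u,u')\in\Gamma$, a minimal chain from $u$ to $u'$ starts with a free curve, of some degree $a$. This curve joins $u$ to a point $u''$ with $(u'',u')\in\Gamma_{e-a}$. The free curves of degree $a$ through a given point sweep out a set of dimension at most $a-1$. Hence $\dim\Gamma\leq(n+e-a+1)+(a-1)=n+e$.
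\end{proof}

Let $Y_d\subset\overline M_d(x,y)$ be the closure of the locus of irreducible curves. It has pure dimension $k$, or is empty.

\begin{prop}\label{prop:positive}
If $a+b=k$, then $\langle\psi^a\pt,\psi^b\pt\rangle_{0,2,d}\geq\int_{Y_d}\psi_1^a\psi_2^b\geq0$.
\end{prop}

\begin{proof}
We estimate the images of the strata under $\pi$. If $z_1$ and $z_2$ lie on the same component and there are $\tau$ trees, then $\pi_2$ is determined by $\pi_1$, and the image has dimension at most $k-\tau$. Otherwise there are two heads, of degrees $e_1$ and $e_2$, with $\tau$ trees in total. They are joined by a middle part, possibly empty, of degree $e=d-e_1-e_2$. The images $u,u'$ of the two attaching points form a point of $\Gamma_e$. The image of the stratum therefore has dimension at most
\[
(e_1-1)+(e_2-1)-\tau-(2n-\dim\Gamma_e)=k-\tau+\dim\Gamma_e-(n+e+1).
\]
By Lemma \ref{lem:chain} this is at most $k$, and it is less than $k$ unless $\tau=0$ and $e=n-3\geq1$. The same count with the diagonal in place of $\Gamma_e$ shows that the locus $u=u'$ has an image of dimension less than $k$.

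Suppose that $\tau=0$, $e=n-3\geq1$ and $u\neq u'$. By (P) and stability, the middle part is irreducible and maps birationally to a rational curve of the smallest possible degree. By bend and break \cite[II.5]{Ko}, only finitely many such curves pass through $u$ and $u'$. Hence $\pi$ has finite fibers on this locus. It is also injective on the locus of irreducible curves.

Consequently, outside the inverse image of a closed set of dimension less than $k$, the stack $\overline M_d(x,y)$ has dimension at most its virtual dimension. On that open substack the virtual class is the fundamental class \cite{BF}. It follows that $\pi_*[\overline M_d(x,y)]^{\vir}-\pi_*[Y_d]$ is effective. The assertion follows since $\psi_1$ and $\psi_2$ are nef on the target.
\end{proof}

\begin{prop}\label{prop:gluing}
Let $e,d_2\geq1$, $d_1=e+d_0$ and $d=d_1+d_2$. Then
\[
\int_{Y_d}(\psi_1+\psi_2)\,\psi_1^{d_1-n-1}\psi_2^{d_2-1}\geq(md_1)^{n-d_0}\,p_e\,p_{d_2}.
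\]
\end{prop}

\begin{proof}
The coordinate $w$ on $C_1$ extends to $C$ as a function which is constant on the attached subcurves. Its differential at $z_2$ depends linearly on its polar part at $z_1$. This gives a section of the tensor product of the two cotangent lines, which vanishes exactly where $z_2\notin C_1$; compare \cite{LP}. Hence $(\psi_1+\psi_2)\cap[Y_d]$ is represented by an effective cycle containing every component of that locus in $Y_d$.

Consider the curves $f\cup g$ with $f\in Z_{d_1}(x)$ very free, $g\in Z_{d_2}(y)$ and $f(0)=g(0)$. They form a family of pure dimension $k-1$, on which $\pi$ is injective and preserves stabilizers. Since $H^1(f^*T_X(-2))=0$ and $H^1(g^*T_X(-1))=0$, they can be smoothed keeping $x$ and $y$ fixed, so they lie in $Y_d$. Let $\Sigma\subset P_{d_1}\times P_{d_2}$ be the closure of their image. The left-hand side of the proposition is at least $\int_\Sigma\psi_1^{d_1-n-1}\psi_2^{d_2-1}$.

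We claim that $\Sigma$ contains $B=B_e(x)\times B_{d_2}(y)$. Let $(f',g)$ be a general point of a component of $Z_e(x)\times Z_{d_2}(y)$. Translations of $w$ move $(f'(0),g(0))$ arbitrarily close to $(x,y)$, so $(f'(0),g(0))\in O$. Join these two points by a very free morphism $f''$ of degree $d_0$. By the same vanishing as above, $f'\cup f''$ can be smoothed to a very free morphism keeping $x$ and $g(0)$ fixed. The image of the chain $f'\cup f''\cup g$ under $\pi$ is $(f',g)$, which proves the claim.

The codimension of $B$ in $\Sigma$ is $d_0-n$. By Lemma \ref{lem:head}, the intersection of $\Sigma$ with $P_e\times P_{d_2}$ has dimension at most $e+d_2-2$, which is the dimension of $B$. Let $V\subset\Sigma$ be irreducible of larger dimension. Then some coordinate $c_{ij}$ of the first factor, with $me<j\leq md_1$, does not vanish identically on $V$. Its divisor is an effective cycle which represents $j\psi_1\cap[V]$ and whose support contains $V\cap B$. Starting from $\Sigma$, we apply this operation to every component, $d_0-n$ times in succession. The result is an effective cycle with integer coefficients which contains every component of $B$. As $\psi_1,\psi_2$ are nef and each $j$ is at most $md_1$, we obtain
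\[
(md_1)^{d_0-n}\int_\Sigma\psi_1^{d_1-n-1}\psi_2^{d_2-1}\geq\int_B\psi_1^{e-1}\psi_2^{d_2-1}.
\]
The right-hand side is $p_ep_{d_2}$ by (\ref{volume}).
\end{proof}

\noindent
(Proof of Theorem \ref{thm:estimate} (3)) The two-point descendants are expressed by the fundamental solution \cite[\S5]{Gi2}. For two point insertions the formula reads
\[
(s(t),s(t))=2\sum_{d\geq1}t^d\Bigl\langle\frac{\pt}{1-\psi},\frac{\pt}{1-\psi}\Bigr\rangle_{0,2,d}.
\]
By Proposition \ref{prop:positive}, the coefficient of $t^d$ is at least $\sum_{a+b=k-1}\int_{Y_d}(\psi_1+\psi_2)\psi_1^a\psi_2^b$, and all these terms are non-negative. Proposition \ref{prop:gluing} gives, for $t>0$,
\[
(s(t),s(t))\geq t^{d_0}(G(t)-1)\sum_{e\geq1}\bigl(m(e+d_0)\bigr)^{n-d_0}p_et^e .
\]
We keep only the terms with $e\leq C't$. For them the first factor in the sum is at least a constant times $t^{n-d_0}$. By (\ref{tail}), $\sum_{1\leq e\leq C't}p_et^e\geq G(t)-2$. Since $G(t)\to\infty$, the assertion follows. \qed

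\section{The product of two Hirzebruch surfaces}

The proof of Theorem \ref{thm:main} gives exact values. The order of $\widehat Q_X$ is the rank of $N$ on $M$, and the defect is the number of blocks of $N$ on $M$ of size one. We use this to show that the bound of Corollary \ref{cor:main} (2) is attained and cannot be replaced by $1$.

Let $S$ be the blow-up of $\PP^2$ at a point, and let $X=S\times S$. Then $b_2(X)=4$ and $b_4(X)=6$. The quantum cohomology of $S$ at $q=1$ is the Jacobian ring of $\xi+\eta+\xi\eta+(\xi\eta)^{-1}$, and this Laurent polynomial represents $c_1$ (\cite{Ba}, \cite{Gi3}). Explicitly, the ring and the class are
\[
\Q[\xi]/(\xi^4+\xi^3-1),\qquad c_1=3\xi+2\xi^2.
\]
The quartic has Galois group $\mathfrak S_4$. Hence the eigenvalues $\lambda_1,\dots,\lambda_4$ of $K$ for $S$ are distinct and are permuted by $\mathfrak S_4$. Since the standard representation of $\mathfrak S_4$ is irreducible, they satisfy no non-trivial rational relation $\sum a_i\lambda_i=0$ with $\sum a_i=0$. The ten numbers $\lambda_i+\lambda_j$, $i\leq j$, are therefore distinct.

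By the product formula \cite{Be}, the connection $\kappa^*\cH$ of $X$ is the tensor square of that of $S$, and $s_X=s_S\otimes s_S$. Since $R=0$, $\cM$ is the smallest subconnection containing $s_X$. It lies in the symmetric square, which has rank ten. It is defined over $\Q$, because $s_X$ has rational coefficients.

The characteristic polynomial of $K$ on $\Sym^2H^*(S)$ has two irreducible factors over $\Q$. One has the four roots $2\lambda_i$, and the other has the six roots $\lambda_i+\lambda_j$ with $i<j$. The space $M_\infty$ is defined over $\Q$, is stable under $K$, and has dimension at least $5$. A limit of $\tilde s_X/\|\tilde s_X\|$ gives a non-zero vector $v\otimes v\in M_\infty$. In an eigenbasis for $S$, the six-dimensional invariant subspace consists of the symmetric tensors with zero diagonal, so it contains no such vector. Therefore $\cM$ is the whole symmetric square.

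The blocks of $N$ on $H^*(S)$ have sizes $3$ and $1$, so those on $M$ have sizes $5,3,1,1$. We conclude that $\widehat Q_X$ is an irreducible symplectic operator of order $6$, and that
\[
\rf\V_X-2\rk\V_X=2=b_4(X)-b_2(X).
\]

\section*{Appendix: A lemma on the Laplace transform}

Let $\mathcal D=\C\langle t,\partial_t\rangle$. The Fourier transform $\widehat\cN$ of a $\mathcal D$-module $\cN$ is the same space, with $\lambda$ acting as $\partial_t$ and $\partial_\lambda$ as $-t$. We use the following standard facts (\cite[Chapters V and XII]{Ma}, \cite[\S2.10]{Ka}). The transform commutes with duality up to $\lambda\mapsto-\lambda$. Suppose that $\cN$ is holonomic, non-singular on $\Gm$, regular at $0$ and of unramified exponential type at $\infty$. Then $\widehat\cN$ is regular on $\PP^1$, and its generic rank is the dimension of the space of vanishing cycles of $\cN$ at $0$. If $\cN$ has no $t$-torsion, this dimension is $\rk\cN-\dim\cN/t\cN$.

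Let $\cV$ be a subquotient of $\kappa^*\cH$, with flat sections $s^a$, $a\in V$. The global sections of the dual connection $\cV^\vee$ form a $\mathcal D$-module of finite length. Let $\cN(\cV)$ be its smallest submodule with $t$-torsion quotient; this is the minimal extension. For $a\in V$, $\sigma\in\cN(\cV)$ and $\operatorname{Re}\lambda$ large, put
\[
I_a(\sigma)=\int e^{-\lambda t}\sigma(s^a)\,dt,
\]
where the path comes from $+\infty$, turns once counterclockwise around $0$ and returns to $+\infty$. Integration by parts shows that $I_a$ is a solution of $\widehat{\cN(\cV)}$. Let $\V$ be the local system of solutions of $\widehat{\cN(\cV)}$.

\begin{lemA}
{\rm(1)} If $\cV$ is a subconnection of $\kappa^*\cH$, the restriction to $\cV$ of any linear form on $H$ belongs to $\cN(\cV)$.

{\rm(2)} The module $\widehat{\cN(\cV)}$ is regular. The map $a\mapsto I_a$ identifies $V/\ker N$ with the stalk of $\V$, and the monodromy at $\lambda=\infty$ with $e^{\pm2\pi iN}$.

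{\rm(3)} If $\cV$ is irreducible and $N\neq0$ on $V$, then $\V$ is irreducible and non-trivial, and $\rf\V-2\rk\V$ is the number of Jordan blocks of $N$ on $V$ of size one. If moreover $\cV^\vee$ is isomorphic to the pull-back of $\cV$ by $t\mapsto-t$, then $\V$ is self-dual.
\end{lemA}

\begin{proof}
We write $\cN=\cN(\cV)$ and $\theta=t\partial_t$.

(1) The lattice $H^\vee[t]$ is stable under $\theta$. Its image in $\cV^\vee/\cN$ is killed by some $t^l$, and hence by $\partial_t^lt^l=(\theta+1)\cdots(\theta+l)$. This image is a quotient of $H^\vee[t]/t^l$, on which $\theta$ has the eigenvalues $0,\dots,l-1$ because $N$ is nilpotent. Thus the image is zero.

(2) The homomorphisms $\cV^\vee\to\C((t))$ are given by the sections $s^a$ with $Na=0$. Each of them maps $\cN$ into $\C[[t]]$, since $\C((t))/\C[[t]]$ is $t$-torsion. Hence
\[
\dim\cN/t\cN=\dim\operatorname{Hom}_{\mathcal D}(\cN,\C[[t]])=b,
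\]
where $b=\dim\ker N$ is the number of Jordan blocks on $V$. By the facts recalled above, $\widehat\cN$ is regular and $\rk\V=\dim V-b$. If $Na=0$, the integrand of $I_a$ is entire, and $I_a=0$. Conversely, suppose that $I_a=0$. For any section $\sigma$ of $\cV^\vee$ and large $l$, we have $t^l\sigma\in\cN$, and $I_a(t^l\sigma)$ is the ordinary Laplace transform of $t^l\sigma(s^{a'})$ with $a'=(e^{2\pi iN}-1)a$. Thus $a'=0$ and $Na=0$. Comparing dimensions gives the identification. When $\lambda$ turns once around $\infty$, the path turns once around $0$, which gives the monodromy.

(3) If $\cV$ is irreducible, every non-zero submodule of $\cV^\vee$ has $t$-torsion quotient. Hence $\cN$ and $\widehat\cN$ are simple. By regularity, $\V$ is irreducible. It is non-trivial, since otherwise $\widehat\cN\simeq\C[\lambda]$ and $\cN$ would be $t$-torsion. Again by regularity, the kernel and the cokernel of $\partial_\lambda$ on $\widehat\cN$ compute the cohomology of $j_*\V^\vee$ on the affine line, where $j$ is the inclusion of the non-singular locus. They have dimensions $0$ and $b$. Let $\delta_z$ be the codimension of the invariants of the local monodromy at $z$. The Euler characteristic gives
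\[
\rk\V-\sum_{z\in\C}\delta_z=-b.
\]
Let $b'$ be the number of blocks of size one. By (2), the monodromy at $\infty$ has $b-b'$ Jordan blocks, so $\delta_\infty=\rk\V-(b-b')$. Adding, we obtain $\rf\V=2\rk\V+b'$. Finally, the dual of $\cN$ is the minimal extension of $\cV$. Under the last hypothesis this is the pull-back of $\cN$ by $t\mapsto-t$, so $\widehat\cN$ is self-dual.
\end{proof}

\end{document}
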